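# Fourier Budgets for Threshold Queries: Quantum Ordered Search to Second Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many comparisons a quantum algorithm needs to search a sorted list of $n$ items. Carolan and Childs recently matched the $\frac1\pi\ln n$ lower bound of Høyer, Neerbek, and Shi up to lower order terms. That lower bound loses a constant factor when errors are allowed, and the additive adversary method cannot raise it above $\frac1\pi\ln n+O(1)$. We show that the exact, expected zero-error, and bounded-error query complexities are all
$$\tfrac1\pi\ln n+\Theta\big((\ln n)^{1/3}\big).$$
The leading constant remains $1/\pi$ for every fixed error probability below $1$. For any constant fraction of this many queries, we find the optimal success probability up to a factor $n^{o(1)}$. Parts of our proofs resemble the weighted Fourier factorizations that Lebeda, Nikolov, and Tang developed for differential privacy.

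## 1 Introduction

In ordered search, we must locate a target in a sorted list by comparing it with list items. Binary search uses $\lceil\log_2 n\rceil$ comparisons, which is optimal classically. Quantum algorithms save only a constant factor, so work on this problem has focused on precise query counts.

Farhi, Goldstone, Gutmann, and Sipser [FGGS99] introduced translation-invariant algorithms and obtained about $0.53\log_2 n$ queries. Semidefinite programming improved the constant [CLP07, CCKS26]. Following Ambainis [Amb99], Høyer, Neerbek, and Shi [HNS02] proved that error probability $\varepsilon\le 1/2$ requires
$$\big(1-2\sqrt{\varepsilon(1-\varepsilon)}\big)\,\tfrac1\pi(\ln n-1)\tag{1}$$
queries. Childs and Lee [CL08] showed that the best adversary bound is $\frac1\pi\ln n+O(1)$, even with negative weights. Recently, Carolan and Childs [CC26] gave an exact algorithm with $\frac1\pi\ln n+o(\ln n)$ queries, and a zero-error algorithm with $\frac1\pi\ln n+O((\ln n)^{3/4})$ expected queries.

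To our knowledge, two questions remained open. The first is the leading constant for bounded error. At $\varepsilon=1/3$, the bound (1) is more than 17 times smaller than the upper bound, and the later bound of Ben-Or and Hassidim [BH08] also loses a constant factor. The second is whether $\frac1\pi\ln n+O(1)$ queries suffice, and, if they do not, how large the next term is. We answer both.

### 1.1 Problem Setup

The input is a position $x\in\{0,\dots,n-1\}$. For $b$ in the same range, let $\chi_b(x)=1$ if $x\ge b$, and $\chi_b(x)=-1$ otherwise. A query applies
$$|b,\omega\rangle\mapsto\chi_b(x)|b,\omega\rangle,$$
where $\omega$ labels the workspace. The index $b=0$ does nothing. An algorithm alternates queries with input-independent unitaries, and ends with a projective measurement. This model is equivalent to the one in [HNS02].

Let $Q_\varepsilon(n)$ be the fewest queries that give error at most $\varepsilon$ on every input, so $Q_0$ is the exact complexity. Let $\overline Q(n)$ be the optimal worst-case expected number of queries for always-correct algorithms that may measure and stop early. Finally, let $P(n,T)$ be the optimal success probability of $T$ queries on a uniformly random input.

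### 1.2 Our Contributions, and Fourier Factorizations

**The second-order term.** Our main result, Theorem 4.7, shows that $\overline Q(n)$ equals $\frac1\pi\ln n+\Theta((\ln n)^{1/3})$, and that the same holds for $Q_\varepsilon(n)$ whenever $0\le\varepsilon\le0.7$. For example, for all large $n$,
$$Q_0(n)\ge\tfrac1\pi\ln n+0.72(\ln n)^{1/3},\qquad Q_{1/3}(n)\ge\tfrac1\pi\ln n+0.32(\ln n)^{1/3}.$$
For every fixed $\varepsilon<1$, we get $|Q_\varepsilon(n)-\frac1\pi\ln n|=O((\ln n)^{1/3})$. We do not determine the optimal coefficient of the second term.

**Searching with fewer queries.** For fixed $0<\beta<1$ and $T=(\beta+o(1))\frac1\pi\ln n$, Theorem 4.4 gives
$$P(n,T)=n^{-E(\beta)+o(1)},\qquad E(\beta):=\tfrac2\pi\Big(\arccos\beta-\beta\operatorname{arcosh}\tfrac1\beta\Big).\tag{2}$$

**Weighted Fourier factorizations.** Lebeda, Nikolov, and Tang [LNT25] factor a translation-invariant query workload by splitting each Fourier coefficient evenly between two factors. Each frequency then consumes privacy budget in proportion to the size of its coefficient. They handle thresholds by embedding them in an invariant workload, and prove near-optimality with a test matrix built from the phases of the threshold's Fourier coefficients.

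We factor the change that one quantum query makes to a Gram matrix. A similar even split shows that a change is achievable if it fits a budget at every frequency. Testing against powers of the threshold's Fourier transform gives the lower bounds. One difference is that the budget comes from the current state, so it moves as the algorithm runs.

**Comparison with earlier work.** Several other ingredients have precedents.

- *Algorithms.* Our one-query criterion is a real-line analogue of the polynomial program of [FGGS99]. Carolan and Childs reached the constant $1/\pi$ through a continuum version of the problem, and through an analytic solution of that program. Section 3 is in the same spirit. Its remainder improves on their stated zero-error bound, but we claim no priority for remainders obtainable from their exact construction. The lower bounds are our main contribution.
- *Moment bounds.* Lemma 4.3 is a multiplicative adversary argument in the sense of Špalek [Špa08]. Its growth rate is the classical weighted bound for the Hilbert transform that comes from the method of Helson and Szegő [HS60].
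- *The second-order bound.* We add a Cramér–Rao type correction to this growth rate. We then control a continuum of moments simultaneously with a maximum principle.

### 1.3 Technical Intuition

Take the Fourier transform of the algorithm's state with respect to the input $x$. Its squared norm is a probability density $p$ on frequencies $\xi$. Initially the state does not depend on $x$, so $\ln|\xi|$ is near $-\ln n$. When the states for different inputs are orthogonal, $\ln|\xi|$ is near $0$. The algorithm must therefore move a distribution through distance $\ln n$.

A query taking $p$ to $p'$ can increase the mean of $\ln|\xi|$ by at most $\pi\int\sqrt{pp'}$. Thus speed close to $\pi$ requires consecutive distributions to overlap almost completely. A smooth bump of width $w$, shifted by about $\pi$, has overlap $1-\Theta(w^{-2})$ with its previous position. Over $T$ queries it falls behind by about $T/w^2$. A wide bump has a different cost: it must travel an extra distance of about $w$ to cross the finish line. The two losses balance at $w=T^{1/3}$.

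### Organization

Section 2 collects background. Section 3 gives the algorithms, and Section 4 proves the lower bounds. One convolution inequality is deferred to Appendix A.

## 2 Preliminaries

### 2.1 Gram Matrices

The Gram matrix of states $(\psi_x)$ is $G(x,x')=\langle\psi_x,\psi_{x'}\rangle$. An algorithm starts from the all-ones matrix $J$, and can identify $x$ with certainty if it reaches $I$. Write $G\to G'$ if there are positive semidefinite matrices $X_b$ such that
$$G=\sum_bX_b,\qquad G'(x,x')=\sum_b\chi_b(x)\chi_b(x')X_b(x,x').$$
Such pairs form a closed convex cone, so we may take mixtures of transitions. Using $b=0$ gives $G\to G$ for every $G\succeq0$.

**Lemma 2.1** ([BSS03]). *If $J=G_0\to\cdots\to G_T$, then some $T$-query algorithm has final Gram matrix $G_T$.*

Two families of vectors with the same Gram matrix are related by an isometry. We may therefore choose any realization of $G_T$ for the final measurement.

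### 2.2 Fourier Analysis

We use $\hat f(\xi)=(2\pi)^{-1/2}\int f(x)e^{i\xi x}dx$. The Hardy space $H^2$ of the upper half-plane consists of the transforms of $L^2$ functions supported on $[0,\infty)$. A product of two $H^2$ functions lies in $H^1$. Conversely, every $H^1$ function is a product of two $H^2$ functions of equal modulus on $\mathbb R$, by inner–outer factorization [Dur70].

For integrable $p\ge0$ and $f\in L^2(\mathbb R)$, define the positive semidefinite $n\times n$ matrices
$$G[p](x,x'):=\int p(\xi)e^{-i\xi(x-x')}d\xi,\qquad G_f(x,x'):=\int f(x-y)\overline{f(x'-y)}\,dy.$$
Plancherel's theorem gives $G_f=G[|\hat f|^2]$. For non-integer $y$, the function $x\mapsto\operatorname{sgn}(x-y)$ agrees on all inputs with some $\pm\chi_b$. Hence
$$G_f\to G_{\operatorname{sgn}\cdot f}.\tag{3}$$
We will often use the matrices
$$R_\gamma(x,x'):=e^{-\gamma|x-x'|},\qquad R_\gamma=G[c_\gamma],\qquad c_\gamma(\xi):=\frac1\pi\operatorname{Re}\frac1{\gamma-i\xi}.$$

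### 2.3 Special Functions

For $0\le s<1$, define
$$\lambda(s):=2\operatorname{arsinh}\tan\frac{\pi s}2=\ln\frac{1+\sin(\pi s/2)}{1-\sin(\pi s/2)}.$$
Then $\lambda'(s)=\pi/\cos(\pi s/2)$, and $\lambda(s)=\pi s+\pi^3s^3/24+O(s^5)$ as $s\to0$. With $s_\beta:=\frac2\pi\arccos\beta$, we have
$$\lambda'(s_\beta)=\pi/\beta,\qquad E(\beta)=s_\beta-\beta\lambda(s_\beta)/\pi.\tag{4}$$

We also need standard facts about the Airy function [DLMF, Ch. 9]. It satisfies $\mathrm{Ai}''(z)=z\,\mathrm{Ai}(z)$, and has its maximum at $z_0=-1.0187\ldots$. On $[z_0,\infty)$ it decreases strictly to $0$, and $-\mathrm{Ai}'(z)/\mathrm{Ai}(z)\sim\sqrt z$ as $z\to\infty$. Differentiation verifies that
$$\mathrm{Ai}'(z)^2-z\,\mathrm{Ai}(z)^2=\int_z^\infty\mathrm{Ai}(t)^2dt.\tag{5}$$
For $z\ge z_0$, put $A(z):=(\mathrm{Ai}(z)/\mathrm{Ai}(z_0))^3$. Also put $\kappa:=(8\pi/9)^{1/3}=1.408\ldots$.

## 3 Upper Bounds from Fourier Factorizations

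We first describe what one query can do to a frequency density. We then give a simple algorithm attaining (2), followed by the exact algorithm.

### 3.1 One Query in the Fourier Basis

**Definition 3.1.** A pair $(p,p')$ of probability densities is *admissible* if there is an $h\in H^1$ with $\operatorname{Re}h=p'-p$ and $|h|\le p+p'$.

The last inequality is the budget at each frequency. It is equivalent to $|\operatorname{Im}h|\le2\sqrt{pp'}$.

**Lemma 3.2.** *If $(p,p')$ is admissible, then $G[p]\to G[p']$.*

*Proof.* Split $h$ evenly as $h=4h_1h_2$, where $h_1,h_2\in H^2$ and $|h_1|=|h_2|$. Define $f$ by $\hat f=h_1-\overline{h_2}$. Then $\operatorname{sgn}\cdot f$ has transform $h_1+\overline{h_2}$, and
$$|h_1\pm\overline{h_2}|^2=\tfrac12(|h|\pm\operatorname{Re}h).$$
The unused budget $r:=\frac12(p+p'-|h|)$ is nonnegative. We have $G[p]=G_f+G[r]$ and $G[p']=G_{\operatorname{sgn}\cdot f}+G[r]$, so the claim follows from (3). ∎

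The next lemma supplies the first and last steps of our algorithms.

**Lemma 3.3.** *If $0<\gamma\le1/n$, then $R_\gamma$ is reachable from $J$ in two transitions. If $\gamma\ge1$, then $R_\gamma\to I$.*

*Proof.* For the first claim, give the intervals $(y,y+\ell)$ the measure $\frac14\gamma^2e^{-\gamma\ell}\,dy\,d\ell$. Those with an endpoint in $[0,n]$ have total measure at most $n\gamma/2<1$. Sample one of them according to this measure, and take the empty interval with the remaining probability. Two inputs at distance $d$ are separated with probability
$$\int_0^\infty2\min(d,\ell)\cdot\tfrac14\gamma^2e^{-\gamma\ell}d\ell=\tfrac12(1-e^{-\gamma d}).$$
Up to a global sign, two queries apply the phase $-1$ exactly to the inputs in the interval. The resulting Gram matrices average to $R_\gamma$.

For the second claim, let $r=e^{-\gamma}$. Let $f$ equal $r$ on $[-1,0)$, equal $(1-r^2)r^k$ on $[k,k+1)$ for integers $k\ge0$, and vanish elsewhere. Then $\|f\|_2=1$. At integer distance $d\ge1$, the positive half-line contributes $(1-r^2)r^d$ to the autocorrelation, and the cross term contributes the same amount. Thus $G_{\operatorname{sgn}\cdot f}=I$. With $\alpha=1/(2-2r^2)\le1$, we get
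$$R_\gamma=\alpha G_f+(1-\alpha)I\to I.\qquad∎$$

### 3.2 Warm-up: Searching with Few Queries

**Lemma 3.4.** *Fix $0<\beta<1$, and let $T=(\beta+o(1))\frac1\pi\ln n$. Some $T$-query algorithm succeeds on every input with probability at least $n^{-E(\beta)-o(1)}$.*

*Proof.* Let $f_0(x)=e^{-|x|}$ and $f_{t+1}=\mathcal H(\operatorname{sgn}\cdot f_t)$, where $\mathcal H$ is the Hilbert transform. These are even unit vectors. Put $g_t(x)=n^{-1/2}f_t(x/n)$. Since $\mathcal H$ preserves the modulus of the Fourier transform, (3) gives $G_{g_t}\to G_{g_{t+1}}$.

At distance $d$, the autocorrelations of $f_0$ and $\operatorname{sgn}\cdot f_0$ are $(1\pm d)e^{-d}$. Hence $R_{1/n}=\frac12G_{g_0}+\frac12G_{\operatorname{sgn}\cdot g_0}$. By Lemma 3.3, in $T$ queries we can reach $\frac12G_{g_t}+\frac12G_{\operatorname{sgn}\cdot g_0}$, where $t=T-2$. Realize the first summand by the functions $y\mapsto g_t(x-y)/\sqrt2$, measure $y$, and round. This succeeds with probability at least $\frac12\Pr[U>\ln 2n]$, where $U=-\ln|X|$ and $X$ has density $|f_t|^2$.

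On even functions, $f\mapsto\mathcal H(\operatorname{sgn}\cdot f)$ multiplies the Mellin transform $\int_0^\infty f(x)x^{z-1}dx$ by
$$\frac2\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{x^{z-1}}{x^2-1}dx=-\cot\frac{\pi z}2.$$
So $f_t$ has Mellin transform $(-\cot(\pi z/2))^t\,\Gamma(z)$. This is analytic for $0<\operatorname{Re}z<1$ and decays exponentially along vertical lines. Plancherel's theorem on the line $\operatorname{Re}z=(1-s)/2$ gives, for $0<s<1$,
$$\mathbb E\,e^{sU}=\frac1\pi\int\left(\frac{\cosh\pi\tau+\sin(\pi s/2)}{\cosh\pi\tau-\sin(\pi s/2)}\right)^t\left|\Gamma\!\left(\tfrac{1-s}2+i\tau\right)\right|^2d\tau=e^{t\lambda(s)+o(t)}.$$
The last step holds because the fraction is continuous in $\tau$ with maximum $e^{\lambda(s)}$.

We finish with the usual change of measure from large deviations. Fix $s\in(s_\beta,1)$ and $\eta>0$ with $\lambda'(s)-\eta>\pi/\beta$. Under the law reweighted by $e^{sU}$, Chernoff's bound shows that $|U/t-\lambda'(s)|\le\eta$ with probability $1-o(1)$. Therefore
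$$\Pr[U>\ln2n]\ge\exp\big(t(\lambda(s)-s\lambda'(s)-s\eta-o(1))\big).$$
Let $\eta\to0$, then $s\to s_\beta$, and use (4). ∎

### 3.3 Exact Search

For an exact algorithm, no part of the distribution may be left behind. We use mixtures of the matrices $R_\gamma$ in which $\ln\gamma$ has a compactly supported density, and move that density at speed $v$. Define
$$S_\pm(y):=\operatorname{sech}(y\pm v/2),\qquad F(y):=\tfrac12\big(\tanh(y+v/2)-\tanh(y-v/2)\big).$$
The following lemma is proved in Appendix A.

**Lemma 3.5.** *There are absolute constants $m,C$ such that, for all large $w$, the density $\rho(a)\propto(1-a^2/w^2)_+^m$ and the speed $v=\pi-C/w^2$ satisfy*
$$\rho*F\le\sqrt{(\rho*S_+)(\rho*S_-)}\quad\text{on }\mathbb R.\tag{6}$$

With these choices, let $p^{(c)}:=\int\rho(a)\,c_{\exp(a+c)}\,da$ for $c\in\mathbb R$.

**Lemma 3.6.** *For every $c$, the pair $(p^{(c)},p^{(c+v)})$ is admissible.*

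*Proof.* Take
$$h(\xi)=\frac1\pi\int\rho(a)\left(\frac1{e^{a+c+v}-i\xi}-\frac1{e^{a+c}-i\xi}\right)da.$$
This function is analytic and $O((1+|\xi|)^{-2})$ in the upper half-plane, so it lies in $H^1$. Its real part is $p^{(c+v)}-p^{(c)}$. For $y=\ln(|\xi|/\gamma)$, we have
$$|\xi|\operatorname{Re}\frac1{\gamma-i\xi}=\tfrac12\operatorname{sech}y,\qquad \xi\operatorname{Im}\frac1{\gamma-i\xi}=\tfrac12(1+\tanh y).$$
Writing $u=\ln|\xi|-c-v/2$, we obtain
$$2\pi|\xi|p^{(c)}=(\rho*S_+)(u),\quad 2\pi|\xi|p^{(c+v)}=(\rho*S_-)(u),\quad 2\pi|\xi||\operatorname{Im}h|=2(\rho*F)(u).$$
The budget condition is now exactly (6). ∎

> **Algorithm 1: Exact ordered search.**
> 1. Set $w=(\ln n)^{1/3}$ and $c=-\ln n-w$. Reach $G[p^{(c)}]$ with two queries.
> 2. While $c<w$, use one query to replace $c$ by $c+v$.
> 3. Use one query to reach $I$, and measure.

**Theorem 3.7.** $Q_0(n)\le\frac1\pi\ln n+O((\ln n)^{1/3})$.

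*Proof.* The matrix in Step 1 is a mixture of matrices $R_\gamma$ with $\gamma\le1/n$. The matrix entering Step 3 is a mixture with $\gamma\ge1$. Lemma 3.3 justifies both steps, and Lemmas 3.2 and 3.6 justify Step 2. By Lemma 2.1, the number of queries is at most
$$4+\frac{\ln n+2w}{\pi-C/w^2}=\frac{\ln n}\pi+O\Big(w+\frac{\ln n}{w^2}\Big).\qquad∎$$

## 4 Lower Bounds

We first show that every algorithm obeys the budget of Definition 3.1. We then derive the leading term, and refine the argument to get the second term.

### 4.1 Arbitrary Algorithms as Factorizations

Fix a $T$-query algorithm with average success probability $P$. Let $\psi_x^t$ be its state after $t$ queries. Define $\Psi_t(x)=n^{-1/2}\psi^t_{\lfloor x\rfloor}$ for real $x\in[0,n)$, and $\Psi_t(x)=0$ elsewhere. Put
$$p_t(\xi):=\|\hat\Psi_t(\xi)\|^2,\qquad M_t(s):=\int|\xi|^sp_t(\xi)\,d\xi.$$
Each $p_t$ is a probability density, and is unchanged by input-independent unitaries. It is bounded and $O(\xi^{-2})$, so $M_t$ is analytic for $|\operatorname{Re}s|<1$.

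Let $p_*(\xi)=2\sin^2(\xi/2)/(\pi\xi^2)$, the squared modulus of the transform of $1_{[0,1)}$. Let $\mu(s)=\int|\xi|^sp_*$. This function is continuous on $(-1,1)$, and $\mu(0)=1$.

**Lemma 4.1.** *For $0\le s<1$, we have $M_0(s)=\mu(s)n^{-s}$ and $P\le\mu(-s)M_T(s)$.*

*Proof.* The first claim follows from $p_0(\xi)=np_*(n\xi)$. For the second, let $\Pi_x$ be the projector for output $x$, and put $\Omega(x)=\Pi_{\lfloor x\rfloor}\Psi_T(x)$. The projectors are mutually orthogonal, so $\|\hat\Omega\|^2=Pp_*$. By Plancherel and Cauchy–Schwarz,
$$P=\langle\Psi_T,\Omega\rangle\le\int\sqrt{p_T\,Pp_*}\le\sqrt{P\,M_T(s)\,\mu(-s)}.\qquad∎$$

Away from $0$, the Fourier transform of a threshold is proportional to $(-i\xi)^{-1}$. Its real powers have constant phase on each half-line. We use them as test functions.

**Lemma 4.2.** *For each $t<T$, there is a real function $j$ with $|j|\le\sqrt{p_tp_{t+1}}$ such that, whenever $|\operatorname{Re}s|<1$,*
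$$M_{t+1}(s)-M_t(s)=2\tan\frac{\pi s}2\int|\xi|^sj(\xi)\,d\xi.\tag{7}$$

*Proof.* Consider coordinate $(b,\omega)$ of $\Psi_t$ just before the next query. Let $f_+$ and $f_-$ be the Fourier transforms of its restrictions to $[b,n)$ and $[0,b)$. The query changes $f_++f_-$ into $f_+-f_-$. Summing over coordinates, put $h=-4\sum f_+\overline{f_-}$. Then
$$\operatorname{Re}h=p_{t+1}-p_t,\qquad|h|\le2\sum(|f_+|^2+|f_-|^2)=p_t+p_{t+1}.$$
Thus $j:=-\frac12\operatorname{sgn}(\xi)\operatorname{Im}h$ satisfies $|j|\le\sqrt{p_tp_{t+1}}$.

The function $h$ is a finite linear combination of the functions $p_*(\xi)e^{id\xi}$ with integers $d\ge1$. Each is entire and $O((1+|\xi|)^{-2})$ in the upper half-plane. For real $|s|<1$, Cauchy's theorem gives
$$0=\int(-i\xi)^sh(\xi)\,d\xi=\int|\xi|^se^{-i\pi s\operatorname{sgn}(\xi)/2}h(\xi)\,d\xi.$$
Taking real parts proves (7) for real $s$. Both sides of (7) are analytic in the strip, so it holds there too. ∎

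### 4.2 Lower Bounds for the Leading Term

**Lemma 4.3.** *For $0\le s<1$, we have $M_{t+1}(s)\le e^{\lambda(s)}M_t(s)$.*

*Proof.* Suppress the argument $s$, and define
$$q=\frac{|\xi|^sp_t}{M_t},\qquad q'=\frac{|\xi|^sp_{t+1}}{M_{t+1}},\qquad g=\frac{|\xi|^sj}{\sqrt{M_tM_{t+1}}},\qquad\Lambda=\ln\frac{M_{t+1}}{M_t}.$$
Here $q,q'$ are probability densities and $|g|\le\sqrt{qq'}$. Hence $\delta:=1-\int g\ge0$. Dividing (7) by $2\sqrt{M_tM_{t+1}}$ gives
$$\sinh(\Lambda/2)=(1-\delta)\tan(\pi s/2),\tag{8}$$
so $\Lambda\le\lambda(s)$. ∎

**Theorem 4.4.** *For all $n,T$ and $0\le s<1$,*
$$P(n,T)\le\mu(s)\mu(-s)\,n^{-s}e^{T\lambda(s)}.\tag{9}$$
*Moreover, if $0<\beta<1$ is fixed and $T=(\beta+o(1))\frac1\pi\ln n$, then $P(n,T)=n^{-E(\beta)+o(1)}$.*

*Proof.* Lemmas 4.1 and 4.3 give (9). Take $s=s_\beta$ and use (4) to bound $P(n,T)$ from above. Lemma 3.4 gives the matching algorithm. ∎

### 4.3 Lower Bounds for the Second Term

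The proof of Lemma 4.3 discarded $\delta$. We now show that $\delta$ cannot be very small when the reweighted distribution is narrow. Note that $(\ln M_{t+1})''(s)$ is the variance of $\ln|\xi|$ under $q'$.

**Lemma 4.5.** *Fix $C\ge1$. Suppose that $0<s\le C/w$, that $w^2/C\le V\le Cw^2$, and that $(\ln M_{t+1})''(s)\le V$. Then, as $w\to\infty$,*
$$\ln\frac{M_{t+1}(s)}{M_t(s)}\le\pi s+\frac{\pi^3s^3}{24}-\frac{\pi^3s}{8V}+o(w^{-3}).$$
*The error term depends only on $C$ and $w$.*

*Proof.* We use the notation of Lemma 4.3. It suffices to show that
$$\delta\ge(1-o(1))\frac{\pi^2}{8V}.\tag{10}$$
Indeed, $\Lambda$ in (8) decreases with $\delta$, and substituting (10) and expanding gives the lemma. We may assume $\delta\le\pi^2/(8V)$, so $\delta=O(w^{-2})$.

Put $\bar q=(q+q')/2$ and $D=\|\sqrt{q'}-\sqrt q\|_2$. Since $g\le\sqrt{qq'}\le\bar q$, we have
$$D^2\le2\delta,\qquad\|\bar q-g\|_1=\delta.$$
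Let $u$ be $\ln|\xi|$ minus its mean under $q'$, so that $\int u^2q'\le V$. Set $\tau=w^{-3/2}$, and write $[f]:=\int e^{i\tau u}f\,d\xi$. Evaluating (7) at $s+i\tau$ and normalizing gives
$$e^{\Lambda/2}[q']-e^{-\Lambda/2}[q]=2\tan\frac{\pi(s+i\tau)}2\,[g].$$
By (8), $e^{\pm\Lambda/2}=1\pm\pi s/2+O(w^{-2})$. The right side equals $\pi(s+i\tau)[\bar q]+O(w^{-2})$. Cancelling $\pi s[\bar q]$, we get
$$[q'-q]=i\pi\tau[\bar q]+O(w^{-2}).\tag{11}$$

Next, write $q'-q=2\sqrt{q'}(\sqrt{q'}-\sqrt q)-(\sqrt{q'}-\sqrt q)^2$. This function integrates to zero, and $|e^{i\tau u}-1|\le\min(2,\tau|u|)$. Cauchy–Schwarz therefore gives
$$|[q'-q]|\le2\tau\sqrt V\,D+2D^2.\tag{12}$$
In particular, $[q'-q]=o(1)$. Also $|[q']-1|\le\tau\sqrt V=o(1)$, so $[\bar q]=1+o(1)$. Since $w^{-2}=o(\tau)$, comparing (11) with (12) yields $2\sqrt V\,D\ge\pi-o(1)$. Together with $D^2\le2\delta$, this proves (10). ∎

We have no advance bound on the variance. However, we need one only where $\ln M_{t+1}$ most exceeds a chosen comparison function, and there the second derivative test provides it.

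**Theorem 4.6.** *Fix $y\le-z_0/\kappa$. If $T=\frac1\pi\ln n+(y+o(1))(\ln n)^{1/3}$, then*
$$P(n,T)\le A(-\kappa y)+o(1).$$

*Proof.* Set $w=\pi(T/24)^{1/3}$, and define
$$K_t(\sigma):=\ln M_t(\sigma/w)+\frac\sigma w(\ln n-\pi t).$$
Then $K_t(0)=0$. Lemmas 4.1 and 4.3 give, uniformly for $t\le T$ and bounded $\sigma\ge0$,
$$K_t(\sigma)\le\sigma^3t/T+o(1).\tag{13}$$

*The comparison function.* Let $r(z)=-\mathrm{Ai}'(z)/\mathrm{Ai}(z)$. By (5), $r'=r^2-z>0$. Thus $r$ maps $[z_0,\infty)$ onto $[0,\infty)$ and has a smooth inverse $z(r)$.Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(r)=3z(r)$. Then $\Phi''=3/(r^2-z)>0$ and $\Phi'(0)>-4$, and $\Phi(r)\sim r^3$ as $r\to\infty$. Substitution and integration by parts give, respectively,
$$\frac{r\Phi'}3=r^3-\frac{3r}{\Phi''},\qquad\Phi(r(z))-3z\,r(z)=-3\int_{z_0}^zr=\ln A(z).\tag{14}$$
Fix $\eta>0$, and for $0\le\theta\le1$ put
$$B(\sigma,\theta):=\Phi\big(\sigma(\theta+\eta)^{1/3}\big)+4\eta^{1/3}\sigma.$$
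The first identity in (14) implies
$$B_\theta=\sigma^3-3\sigma/B_{\sigma\sigma}.\tag{15}$$
We have $B(0,\theta)=0$, and convexity gives $B(\sigma,0)\ge0$. For every sufficiently large constant $\Sigma$, we also have $B(\Sigma,\theta)\ge\Sigma^3\theta$ for all $\theta\in[0,1]$. Fix such a $\Sigma$. On $[0,\Sigma]\times[0,1]$, the function $B$ is smooth and $B_{\sigma\sigma}$ lies between two positive constants.

*The maximum principle.* Let
$$\Delta_t:=\max_{0\le\sigma\le\Sigma}\big(K_t(\sigma)-B(\sigma,t/T)\big).$$
By (13), $\Delta_0\le o(1)$. Likewise, $\Delta_{t+1}\le o(1)$ if its maximum is attained at an endpoint.

Otherwise, at an interior maximizer $\sigma$, we have $K_{t+1}''(\sigma)\le B_{\sigma\sigma}(\sigma,(t+1)/T)$. Apply Lemma 4.5 with $s=\sigma/w$ and $V=w^2B_{\sigma\sigma}$. Using $w^3=\pi^3T/24$ and (15), we obtain
$$K_{t+1}(\sigma)-K_t(\sigma)\le\frac{\sigma^3-3\sigma/B_{\sigma\sigma}+o(1)}T=B\Big(\sigma,\frac{t+1}T\Big)-B\Big(\sigma,\frac tT\Big)+o(1/T).$$
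So in this case $\Delta_{t+1}\le\Delta_t+o(1/T)$. All errors are uniform in $t$ and in the algorithm, and hence $\Delta_T\le o(1)$. Since $\eta$ can be arbitrarily small and $\Sigma$ arbitrarily large, every fixed $\sigma\ge0$ satisfies
$$K_T(\sigma)\le\Phi(\sigma)+o(1).$$

*The success probability.* Let $z=-\kappa y$, so that $(\ln n-\pi T)/w\to3z$. Lemma 4.1 gives
$$\ln P\le\Phi(\sigma)-3z\sigma+o(1).$$
Take $\sigma=r(z)$, and use the second identity in (14). ∎

We can now combine the bounds. For $0\le\varepsilon<1$, let $y_\varepsilon:=-A^{-1}(1-\varepsilon)/\kappa$.

**Theorem 4.7.** *There are absolute constants $c,C>0$ such that, for every fixed $0\le\varepsilon<1$ and all large $n$,*
$$(y_\varepsilon-o(1))(\ln n)^{1/3}\le Q_\varepsilon(n)-\tfrac1\pi\ln n\le C(\ln n)^{1/3}$$
*and*
$$c(\ln n)^{1/3}\le\overline Q(n)-\tfrac1\pi\ln n\le C(\ln n)^{1/3}.$$
*Moreover, $y_0>0.72$, $y_{1/3}>0.32$, and $y_\varepsilon>0$ for all $\varepsilon\le0.7$.*

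*Proof.* Both upper bounds follow from Theorem 3.7. If $y<y_\varepsilon$, then $A(-\kappa y)<1-\varepsilon$, so Theorem 4.6 gives the lower bound on $Q_\varepsilon$. The numerical claims follow from the values of $z_0$ and $\kappa$, together with
$$\mathrm{Ai}(z_0)=0.5356\ldots,\qquad\mathrm{Ai}(-0.46)=0.4673\ldots,\qquad\mathrm{Ai}(0)=0.3550\ldots.$$
These give $A(-0.46)<2/3$ and $A(0)<0.3$.

For the expected complexity, write $L=\ln n$ and $T_0=\lfloor L/\pi+y_0L^{1/3}\rfloor$. On a uniform input, an always-correct algorithm stops within $T$ queries with probability at most $P(n,T)$. Therefore
$$\overline Q(n)\ge T_0-\sum_{T<T_0}P(n,T).$$
For $T=L/\pi+yL^{1/3}\le T_0$, taking $s=L^{-1/3}$ in (9) gives $P(n,T)=O(e^{\pi y})$. With this dominating function, Theorem 4.6 and the reverse Fatou lemma yield
$$\limsup_{n\to\infty}L^{-1/3}\sum_{T<T_0}P(n,T)\le\frac1\kappa\int_{z_0}^\infty A(z)\,dz<\frac1\kappa\int_{z_0}^\infty\frac{\mathrm{Ai}(z)^2}{\mathrm{Ai}(z_0)^2}\,dz=y_0.$$
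The last equality is (5) at $z_0$. The strict inequality provides the constant $c$. ∎

## References

- [Amb99] A. Ambainis. A better lower bound for quantum algorithms searching an ordered list. *FOCS*, 1999.
- [BH08] M. Ben-Or and A. Hassidim. The Bayesian learner is optimal for noisy binary search (and pretty good for quantum as well). *FOCS*, 2008.
- [BSS03] H. Barnum, M. Saks, and M. Szegedy. Quantum query complexity and semi-definite programming. *CCC*, 2003.
- [CC26] J. Carolan and A. M. Childs. Optimal quantum algorithms for ordered search. arXiv:2609.34293, 2026.
- [CCKS26] J. Carolan, A. M. Childs, M. Kovacs-Deak, and L. Schaeffer. Translation-invariant quantum algorithms for ordered search are optimal. *ACM Transactions on Quantum Computing*, 2026.
- [CL08] A. M. Childs and T. Lee. Optimal quantum adversary lower bounds for ordered search. *ICALP*, 2008.
- [CLP07] A. M. Childs, A. J. Landahl, and P. A. Parrilo. Quantum algorithms for the ordered search problem via semidefinite programming. *Physical Review A* 75, 2007.
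- [DLMF] *NIST Digital Library of Mathematical Functions.*
- [Dur70] P. L. Duren. *Theory of $H^p$ Spaces.* Academic Press, 1970.
- [FGGS99] E. Farhi, J. Goldstone, S. Gutmann, and M. Sipser. Invariant quantum algorithms for insertion into an ordered list. arXiv:quant-ph/9901059, 1999.
- [HNS02] P. Høyer, J. Neerbek, and Y. Shi. Quantum complexities of ordered searching, sorting, and element distinctness. *Algorithmica* 34, 2002.
- [HS60] H. Helson and G. Szegő. A problem in prediction theory. *Annali di Matematica Pura ed Applicata* 51, 1960.
- [LNT25] C. J. Lebeda, A. Nikolov, and H. Tang. Weighted Fourier factorizations: Optimal Gaussian noise for differentially private marginal and product queries. arXiv:2512.21499, 2025.
- [Špa08] R. Špalek. The multiplicative quantum adversary. *CCC*, 2008.

## A Deferred Proof from Section 3.3

*Proof of Lemma 3.5.* We first check (6) for exponentials. We then compare $\rho$ with an exponential where its logarithmic slope is moderate, and treat the tails separately.

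*Exponentials.* We have $F=\frac12\,1_{[-v/2,v/2]}*\operatorname{sech}^2$. The standard Laplace transforms of $\operatorname{sech}$ and $\operatorname{sech}^2$ give, for $|s|<1$,
$$\int e^{-sy}S_\pm(y)\,dy=\frac{\pi e^{\pm sv/2}}{\cos(\pi s/2)},\qquad\int e^{-sy}F(y)\,dy=\frac{\pi\sinh(sv/2)}{\sin(\pi s/2)}.\tag{16}$$
Values at $s=0$ are understood as limits.

Fix $s_0\in(0,1)$ with $\cos(\pi s_0/2)=10^{-3}$. Comparing Taylor coefficients shows that $\tan x-\sinh x\ge x^3/6$ on $[0,\pi/2)$. Thus there is a constant $c_1\in(0,1]$ such that
$$\frac{\sinh(sv/2)}{\tan(\pi s/2)}\le\frac v\pi(1-c_1s^2)\qquad(|s|\le s_0,\ 0\le v\le\pi).\tag{17}$$
Over the same range, let $C_1\ge1$ bound the second moments of the probability densities proportional to $e^{-sy}S_\pm(y)$. Choose
$$m=\lceil8C_1/c_1\rceil,\qquad w^2\ge12C_1m,\qquad v=\pi(1-3C_1m/w^2).$$
In particular, $v\ge3\pi/4$.

*Moderate slope.* For $|u|<w$, put
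$$\alpha=\frac{-2u}{w^2-u^2},\qquad\nu=\frac1{w^2-u^2},\qquad s=m\alpha.$$
Then $\rho(u-y)/\rho(u)=(1-\alpha y-\nu y^2)_+^m$, and $\nu\le w^{-2}+\alpha^2/4$.

For $z\ge0$ and real $x$, we have $(1-x-z)_+e^x\ge1-x^2-3z$. This follows from $1+x\le e^x\le3$ when $|x|\le1$, and the right side is negative otherwise. Together with Bernoulli's inequality and $1-x\le e^{-x}$, it gives
$$e^{-sy}(1-\zeta y^2)\le\frac{\rho(u-y)}{\rho(u)}\le e^{-sy},\qquad\zeta:=\frac{2s^2}m+\frac{3m}{w^2}.\tag{18}$$
Suppose $|s|\le s_0$. Our choices ensure that $C_1\zeta\le1/2$ and $\frac v\pi(1-c_1s^2)\le1-C_1\zeta$. By (16)–(18),
$$(\rho*F)(u)\le\frac{\pi\rho(u)}{\cos(\pi s/2)}(1-C_1\zeta)\le\sqrt{(\rho*S_+)(u)\,(\rho*S_-)(u)}.$$

*The tails.* Let $u_0\in(-w,0)$ be the point where $s=s_0$. We have proved (6) for $|u|\le|u_0|$. By symmetry, it remains to consider $u\le u_0$.

Let $Y_u$ have density proportional to $\rho(u-y)\operatorname{sech}y$. Because $\rho$ is log-concave, $\rho(u-y)/\rho(u_0-y)$ is nonincreasing in $y$ on the union of the two supports. Hence $Y_u$ is stochastically at most $Y_{u_0}$. The function $\ell(y)=\min(1,2e^y)$ is nondecreasing and dominates $\operatorname{sech}y$. Applying (18) at $u_0$, we get
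$$\frac{(\rho*\operatorname{sech}^2)(u)}{(\rho*\operatorname{sech})(u)}\le\mathbb E\,\ell(Y_{u_0})\le\frac{\int e^{-s_0y}\ell(y)\operatorname{sech}y\,dy}{\pi/(2\cos(\pi s_0/2))}\le\frac6{500\pi}<\frac1{185}.$$
Here we bounded the integrand by $2e^{-y}$ for $y\ge0$, and by $4e^y$ for $y<0$.

Finally, $\ln\operatorname{sech}$ is $1$-Lipschitz and $v\le\pi$, so $F\le37\operatorname{sech}^2$ and $S_\pm\ge\frac15\operatorname{sech}$. It follows that $(\rho*F)(u)\le(\rho*S_\pm)(u)$ for both signs, which proves (6). ∎
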